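\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[breaklinks]{hyperref}
\usepackage[shortlabels]{enumitem}
\usepackage[capitalize]{cleveref}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\tC}{\widetilde{C}}
\newcommand{\oK}{\overline{K}}
\newcommand{\oE}{\overline{E}}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\df}{def}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
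\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\AddToHook{env/corollary/begin}{\crefalias{theorem}{corollary}}
\AddToHook{env/lemma/begin}{\crefalias{theorem}{lemma}}
\AddToHook{env/proposition/begin}{\crefalias{theorem}{proposition}}
\AddToHook{env/definition/begin}{\crefalias{theorem}{definition}}
\AddToHook{env/example/begin}{\crefalias{theorem}{example}}
\AddToHook{env/remark/begin}{\crefalias{theorem}{remark}}

\title[Severi varieties of Frobenius split surfaces]
{The dimension of Severi varieties on Frobenius split surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study families of curves on a smooth projective surface $X$ in
characteristic $p$. Over the complex numbers, integral curves $C$ of geometric
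genus $g$ depend on at most
\[
    g+\max\{-K_X\cdot C-1,\,0\}
\]
parameters. This bound can fail in characteristic $p$. We prove that it holds
on every Frobenius split surface, for all $p$ and all $g$. When the splitting
comes from an anticanonical section, as it does for ordinary K3 and abelian
surfaces, the genus can be replaced by the $p$-rank. For varieties of any
dimension that are split in this way, we also prove that the general member of
every complete linear system has invertible Hasse--Witt matrix, and that the
strata defined by the stable rank have the expected codimension.
The dimension bound extends Tyomkin's theorem for toric surfaces in
\cite{Tyo13}.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$, and let $X$ be
a smooth connected projective surface over $k$. By a \textbf{family of integral
curves} on $X$ we mean an integral locally closed subscheme $Z$ of the Hilbert
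scheme $\Hilb(X)$ whose generic member $C$ is a geometrically integral curve.
Let $\tC$ be the normalization of $C$ over an algebraic closure of $k(Z)$, and
let $\nu:\tC\to X$ be the natural map. The \textbf{genus} $g$ and the
\textbf{$p$-rank} $f$ of the family are those of $\tC$. Thus $0\le f\le g$, and
$\tC$ is \textit{ordinary} when $f=g$. The integral curves of geometric genus
$g$ form a locally closed subset of $\Hilb(X)$, the \textbf{Severi variety} of
genus $g$.

In characteristic zero, every family of integral curves satisfies
\begin{equation}
    \label{E:bound}
    \dim Z\le g+\max\{-K_X\cdot C-1,\,0\}.
\end{equation}
For the plane this is a theorem of Zariski \cite{Zar82}, and it is the first
step in Harris's solution of the Severi problem \cite{Har86}. See \cite{DS17}
for other surfaces. In characteristic $p$, the inequality is false in general.
For instance, the Fermat quartic surface is unirational when $p\equiv3\pmod 4$
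(see \cite{Shi74}), so it carries a family with $g=0$, $K_X\cdot C=0$ and
$\dim Z\ge1$.

This raises the problem of finding the surfaces on which \eqref{E:bound}
survives. Tyomkin proved it for toric surfaces in \cite{Tyo13} by tropical
methods, and Christ, He and Tyomkin went on to solve the Severi problem for the
plane in every characteristic \cite{CHT23}. For other surfaces, the results
known to us concern curves of small genus. Beheshti, Lehmann, Riedl and Tanimoto
\cite{BLRT23} treat rational curves on del Pezzo surfaces for most $p$, and find
pathological families on weak del Pezzo surfaces when $p=2,3$. Chen, Gounelas
and Liedtke \cite{CGL22} treat curves of genus at most one on K3 surfaces that
are not uniruled. Patakfalvi and Zdanowicz \cite{PZ21} prove that ordinary
varieties with trivial canonical bundle are not uniruled, which for surfaces is
the case $g=0$ of \eqref{E:bound}.

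Following Mehta and Ramanathan \cite{MR85}, a variety $X$ is \textbf{Frobenius
split} if $\OO_X\to F_*\OO_X$ splits as a map of $\OO_X$-modules. On a smooth
variety, a splitting is given by a section of $\omega_X^{1-p}$. If this section
is $\tau^{p-1}$ for some $\tau\in H^0(X,\omega_X^{-1})$, we say that $X$ is
\textbf{split by the anticanonical section} $\tau$. Smooth projective toric
varieties, flag varieties $G/B$, ordinary abelian varieties and ordinary K3
surfaces are all split by anticanonical sections (see \cite{BK05}). Every del
Pezzo surface is Frobenius split when $p>5$ (see \cite{Hara98}).

Our first main theorem shows that a splitting is enough for \eqref{E:bound},
with no condition on the characteristic, the genus or the class of the curves.

\begin{theorem}
    \label{T:severi}
    Let $X$ be a smooth projective Frobenius split surface, and let $Z$ be a
    family of integral curves on $X$ with $\dim Z\ge1$, genus $g$ and $p$-rank
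    $f$.
    \begin{enumerate}[(1)]
        \item We have $\dim Z\le g+\max\{-K_X\cdot C-1,\,0\}$.
        \item Suppose that $X$ is split by an anticanonical section with divisor
        $\Delta$, and let $r\le -K_X\cdot C$ be the number of points of
        $\nu^{-1}(\Delta)$. Then
        \[
            \dim Z\le f+\max\{r-1,\,0\}.
        \]
    \end{enumerate}
\end{theorem}

The classical proof does not adapt to this setting. It attaches a differential
form on $\tC$ to each tangent vector of $Z$, and shows that the singularities of
$C$ give this form no poles. In characteristic $p$ such poles do occur, already
on $\P^2$, as \cref{Ex:cusp} shows. We prove instead that a twisted Cartier
operator removes the poles while keeping the forms linearly independent.

\begin{corollary}[Expected dimension]
    \label{C:expected}
    Let $X$ be a smooth projective Frobenius split surface. Every irreducible
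    component of the Severi variety of genus $g$ whose members satisfy
    $-K_X\cdot C>0$ has dimension $-K_X\cdot C+g-1$. If $X$ is split by an
    anticanonical section, then the generic member of such a component has
    ordinary normalization.
\end{corollary}

\begin{corollary}[K3 and abelian surfaces]
    \label{C:K3}
    Let $Z$ be a family of integral curves of genus $g$ and $p$-rank $f$ on $X$.
    \begin{enumerate}[(1)]
        \item If $X$ is an ordinary K3 surface, then $\dim Z\le f\le g$.
        \item If $X$ is an ordinary abelian surface and $Z$ lies in an ample
        linear system, then $\dim Z\le f-2\le g-2$.
    \end{enumerate}
\end{corollary}

In particular, an integral curve on an ordinary K3 surface cannot move through
curves whose normalizations have $p$-rank zero. We do not settle
\eqref{E:bound} for K3 surfaces of finite height greater than one, which are not
Frobenius split.

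The same mechanism governs divisors in higher dimension. For an effective
divisor $D$ on a smooth projective variety of dimension $n$, the
\textbf{defect} $\df(D)$ is the dimension of the subspace of $H^{n-1}(D,\OO_D)$
on which Frobenius is nilpotent. Thus $\df(D)=0$ means that the Hasse--Witt
matrix of $D$ is invertible, and $\df(D)=g-f$ for a smooth connected curve.
Koblitz \cite{Kob75} posed the problem of finding the defect of a general
hypersurface section of a given variety, and showed that it is zero for general
hypersurfaces in $\P^n$. Illusie \cite{Ill90} proved that general complete
intersections in $\P^n$ are ordinary. Adolphson and Sperber \cite{AS16} obtained
generic invertibility by isolating a term of the Hasse--Witt determinant, and
Huang, Lian, Yau and Yu \cite{HLYY23} treated hypersurfaces in toric and flag
varieties. Our second theorem applies to every complete linear system, and it
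describes all the strata. It is an analogue of the theorem of Faber and van der
Geer \cite{FvdG04} on the $p$-rank strata of the moduli space of curves.

\begin{theorem}
    \label{T:divisors}
    Let $X$ be a smooth connected projective variety of dimension $n\ge2$ that
    is split by an anticanonical section, and let $L$ be a line bundle with
    $H^0(X,L)\ne0$. For $c\ge0$, set
    $\Sigma_c=\{D\in|L| \mid \df(D)\ge c\}$.
    \begin{enumerate}[(1)]
        \item The set $\Sigma_c$ is closed, and each of its irreducible
        components has codimension $c$ in $|L|$. In particular, the general
        member of $|L|$ has invertible Hasse--Witt matrix.
        \item Every $c$ with $0\le c\le\min\{h^0(\omega_X\otimes L),\dim|L|\}$
        is the defect of some member of $|L|$.
        \item For every basis of $H^0(X,L)$, some nonzero $\F_p$-linear
        combination of the basis defines a divisor of defect zero.
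    \end{enumerate}
\end{theorem}

The divisors in (2) and (3) are not asserted to be smooth.

Both theorems rest on determinants that cannot vanish because one of their
coefficients is forced to equal $1$. \cref{S:cartier} reviews the Cartier
operator, Frobenius splittings and the stable rank. \cref{S:curves} attaches
differential forms to a family of curves, proves that their iterates stay
independent, and bounds the poles of those iterates. \cref{S:linear} proves the
corresponding rank estimate for linear systems. \cref{S:main} deduces the
results stated above.

\section{Cartier operators and Frobenius splittings}
\label{S:cartier}

This section collects the standard facts that we need. Throughout the paper,
$q=p^e$ with $e\ge1$.

\subsection{The Cartier operator}
Let $E$ be a finitely generated field over a perfect field of characteristic
$p$. The Cartier operator $\cC$ is an additive map from closed differential
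forms on $E$ to differential forms on $E$. It satisfies
\[
    \cC(u^p\theta)=u\,\cC(\theta),\quad
    \cC(du)=0,\quad
    \cC(u^{p-1}du)=du,\quad
    \cC(\theta\wedge\theta')=\cC(\theta)\wedge\cC(\theta');
\]
see \cite[Theorem 7.2]{Katz70}. Suppose that $dz_1,\dots,dz_m$ is a basis of
$\Omega^1_E$, and write $dz=dz_1\wedge\dots\wedge dz_m$. The monomials $z^I$
with $I\in\{0,\dots,q-1\}^m$ form a basis of $E$ over $E^q$, and
\begin{equation}
    \label{E:top}
    \cC^e\Bigl(\sum_I u_I^q\,z^I\,dz\Bigr)=u_{(q-1,\dots,q-1)}\,dz.
\end{equation}
At a point $P$ of a smooth curve over an algebraically closed field, with
uniformizer $z$, the operator is given by
$\cC(\sum_j c_jz^j\,dz/z)=\sum_j c_{pj}^{1/p}z^j\,dz/z$. Hence every rational or
formal meromorphic form $\beta$ satisfies
\begin{equation}
    \label{E:local}
    \ord_P(\cC\beta)+1\ge\frac{\ord_P(\beta)+1}{p},
    \qquad
    \Res_P(\cC\beta)=(\Res_P\beta)^{1/p}.
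\end{equation}

\subsection{Splittings}
\label{SS:splittings}
Let $X$ be smooth and connected. A splitting is an additive map
$\varphi:\OO_X\to\OO_X$ with $\varphi(u^pv)=u\varphi(v)$ and $\varphi(1)=1$.
By \cite[Section 1.3]{BK05}, it is given by a section
$\sigma\in H^0(X,\omega_X^{1-p})$ in the following way. If $\omega_0$ is a
nonzero rational form of top degree and $\sigma=a\,\omega_0^{1-p}$, then
\begin{equation}
    \label{E:splitting}
    \varphi(u)\,\omega_0=\cC(au\,\omega_0).
\end{equation}
Set $a_e=a^{1+p+\dots+p^{e-1}}$. Iterating the identity $\varphi(1)=1$ gives
\begin{equation}
    \label{E:iterate}
    \cC^e(a_e\,\omega_0)=\omega_0.
\end{equation}
We put $\Delta=\dv(\sigma)/(p-1)$. This is an effective $\Q$-divisor that is
numerically equivalent to $-K_X$. If $\sigma=\tau^{p-1}$, then
$\Delta=\dv(\tau)$. The section $\sigma$ also defines a splitting after any
extension of $k$ to a larger algebraically closed field.

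\subsection{The stable rank}
Let $\Phi$ be a $p$-linear or $p^{-1}$-linear endomorphism of a
finite-dimensional vector space over an algebraically closed field. The space is
canonically the direct sum of a part on which $\Phi$ is nilpotent and a part on
which $\Phi$ is bijective, and passing to either part is an exact functor. The
dimension of the second part is the \textit{stable rank} of $\Phi$. It equals
the rank of $\Phi^e$ as soon as $e$ is at least the dimension of the space.

\begin{lemma}
    \label{L:log-rank}
    Let $\tC$ be a smooth connected projective curve of $p$-rank $f$, and let
    $B$ be a set of $r$ points on it. The stable rank of $\cC$ on
    $H^0(\tC,\Omega^1(B))$ is $f+\max\{r-1,0\}$.
\end{lemma}
\begin{proof}
    The stable rank on $H^0(\tC,\Omega^1)$ is $f$. Taking residues identifies
    the quotient with the space of $r$-tuples with sum zero, and $\cC$ is
    bijective on this space by \eqref{E:local}.
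\end{proof}

We also need the purity of the stable rank, which for abelian varieties goes
back to Oort \cite{Oort74}. We recall a proof.

\begin{lemma}[Purity]
    \label{L:purity}
    Let $S$ be an integral affine variety over $k$, and let $G$ be a square
    matrix of regular functions on $S$. The stable rank of
    $v\mapsto Gv^{(p)}$ is lower semicontinuous on $S$, and every irreducible
    component of the locus where it is less than its generic value has
    codimension one.
\end{lemma}
\begin{proof}
    If $G$ has size $m$, the stable rank is the rank of
    $GG^{(p)}\cdots G^{(p^{m-1})}$, which gives the first claim. Let $\rho$ be
    the generic value and $U$ the open set on which it is attained. The
    equations $v=Gv^{(p)}$ define an affine \'etale group scheme $\Gamma$ over
    $S$. Each geometric fiber is an $\F_p$-vector space whose dimension is the
    stable rank. The $\F_p$-independent tuples form an open and closed
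    subscheme of the fiber power $\Gamma^\rho$. This subscheme is affine and is
    a $\GL_\rho(\F_p)$-torsor over $U$, so $U$ is affine. The complement of a
    nonempty affine open set in $S$ has pure codimension one.
\end{proof}

\section{Differential forms attached to a family of curves}
\label{S:curves}

In this section, $X$ is a smooth projective surface with a splitting $\sigma$,
and $Z$ is a family of integral curves of dimension $d\ge1$. We construct $d$
rational forms on $\tC$ in \cref{SS:forms}. In \cref{SS:independence} we show
that all their iterates under a twisted Cartier operator are independent, and in
\cref{SS:poles} we bound the poles of the high iterates.

\subsection{The characteristic forms}
\label{SS:forms}
Let $K=k(Z)$, so that $C\subset X_K$. Let $E=K(C)$, and let
$\oE=E\otimes_K\oK$ be the function field of $\tC$. The generic point of $C$
maps to the generic point of $X$. Otherwise $C$ would be the base change of a
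curve defined over $k$, and $d$ would be zero. Thus $k(X)\subset E$, and every
divisor on $X$ can be pulled back by $\nu$.

Choose separating transcendence bases $t_1,\dots,t_d$ of $K/k$ and $x,y$ of
$k(X)/k$. Let $\partial_x,\partial_y,\partial_1,\dots,\partial_d$ be the
corresponding derivations of $k(X)\otimes_kK$, and let $s$ be an equation for
$C$ at its generic point. Since $C$ is geometrically reduced, $\partial_xs$ and
$\partial_ys$ do not both vanish in $E$. We may assume that $\partial_ys\ne0$ in
$E$. Then $dx,dt_1,\dots,dt_d$ is a basis of $\Omega^1_{E/k}$, and
\begin{equation}
    \label{E:dy}
    dy=-\frac{\partial_xs}{\partial_ys}\,dx+\sum_{i=1}^d h_i\,dt_i,
    \qquad
    h_i\coloneqq-\frac{\partial_is}{\partial_ys}\in E.
\end{equation}

\begin{lemma}
    \label{L:KS}
    The elements $h_1,\dots,h_d$ are linearly independent over $K$.
\end{lemma}
\begin{proof}
    Since $Z$ is a subscheme of $\Hilb(X)$, the tangent map
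    $\Der_k(K)\to H^0(C,N_{C/X_K})$ is injective. It sends $\partial_i$ to the
    first-order deformation with equation $s+\varepsilon\,\partial_is$. A
    section of the line bundle $N_{C/X_K}$ on the integral curve $C$ is
    determined by its generic value. Hence the images of the $\partial_is$ in
    $E$ are independent over $K$.
\end{proof}

\begin{definition}
    \label{D:forms}
    The \textbf{characteristic forms} of $Z$ are the forms
    $\alpha_i=h_i\,dx\in\Omega^1_{\oE/\oK}$ for $1\le i\le d$. Write
    $\sigma=a\,(dx\wedge dy)^{1-p}$ with $a\in k(X)^\times$. The
    \textbf{twisted Cartier operator} on $\Omega^1_{\oE/\oK}$ is
    \[
        \Psi(\alpha)=\cC(a\alpha),
    \]
    where $\cC$ is the Cartier operator of $\oE/\oK$. Its iterates are
    $\Psi^e(\alpha)=\cC^e(a_e\alpha)$.
\end{definition}

\subsection{A nonvanishing determinant}
\label{SS:independence}
We pull back a top-degree form from $X^d$ to the $d$-fold fiber power of the
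family, in the manner of Mumford's study of zero-cycles \cite{Mum68}. We then
apply \eqref{E:top} to it in two different systems of coordinates.

\begin{proposition}
    \label{P:independence}
    For every $e\ge1$, the forms $\Psi^e(\alpha_1),\dots,\Psi^e(\alpha_d)$ are
    linearly independent over $\oK$.
\end{proposition}
\begin{proof}
    The monomials $x^mt^I$ with exponents less than $q$ form a basis of $E$ over
    $E^q$, and the $t^I$ form a basis of $KE^q$ over $E^q$. We can therefore
    write
    \[
        a_eh_i=\sum_{m=0}^{q-1}b_{i,m}\,x^m,\qquad b_{i,m}\in KE^q\subset\oE^{\,q}.
    \]
    Put $b_i=b_{i,q-1}$. By \eqref{E:top}, $\Psi^e(\alpha_i)=b_i^{1/q}\,dx$.
    Since $\oE=E\otimes_K\oK$, it suffices to prove that $b_1,\dots,b_d$ are
    independent over $K$.

    The tensor product of $d$ copies of $E$ over $K$ is a domain, because $C$ is
    geometrically integral. Let $M$ be its field of fractions, and let $u^{(j)}$
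    denote the image of $u\in E$ under the $j$-th embedding. The differentials
    of
    \begin{equation}
        \label{E:coordinates}
        x^{(1)},\dots,x^{(d)},\ t_1,\dots,t_d
    \end{equation}
    form a basis of $\Omega^1_{M/k}$. Let $\Theta_0$ be their wedge product.
    By \eqref{E:dy},
    \[
        \Theta\coloneqq\bigwedge_{j=1}^d\bigl(dx^{(j)}\wedge dy^{(j)}\bigr)
        =\pm\det\bigl(h_i^{(j)}\bigr)\,\Theta_0.
    \]
    This determinant is the alternating sum of the permutations of the tensor
    $h_1\otimes\dots\otimes h_d$. Those tensors are independent by \cref{L:KS},
    so $\Theta\ne0$. Hence the differentials of the $x^{(j)}$ and $y^{(j)}$ form
    a second basis of $\Omega^1_{M/k}$.

    Consider the form $\Xi=\prod_j a_e^{(j)}\cdot\Theta$. By \eqref{E:iterate},
    the coefficient of $(xy)^{q-1}$ in the expansion of $a_e$ over $k(X)^q$ is
    $1$. So the coefficient of $\prod_j(x^{(j)}y^{(j)})^{q-1}$ in the expansion
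    of $\prod_ja_e^{(j)}$ over $M^q$ is $1$. Applying \eqref{E:top} to $M/k$ in
    the second basis, we obtain
    \[
        \cC^e(\Xi)=\Theta\ne0.
    \]

    On the other hand, $\Xi=\pm\det\bigl((a_eh_i)^{(j)}\bigr)\Theta_0$, and
    multilinearity gives
    \[
        \det\bigl((a_eh_i)^{(j)}\bigr)
        =\sum_{0\le m_1,\dots,m_d<q}
        \det\bigl(b_{i,m_j}^{(j)}\bigr)\prod_{j=1}^d\bigl(x^{(j)}\bigr)^{m_j}.
    \]
    Each determinant on the right lies in $KM^q$, which is spanned over $M^q$ by
    the monomials $t^I$. Thus, when \eqref{E:top} is applied in the coordinates
    \eqref{E:coordinates}, only the term with $m_1=\dots=m_d=q-1$ can contribute
    to $\cC^e(\Xi)$. It follows that $\det\bigl(b_i^{(j)}\bigr)\ne0$. A
    $K$-linear relation among the $b_i$ would make this determinant vanish, so
    there is none.
\end{proof}

\subsection{Poles and residues}
\label{SS:poles}
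Write $\nu^*\Delta=\sum_P\delta_PP$, and let $B$ be the set of points
$P\in\tC$ with $\delta_P>0$. For $P\in\tC$ and a rational form $\alpha$, set
\[
    w_P=\frac{\ord_P(a)}{p-1},\qquad v_P(\alpha)=\ord_P(\alpha)+1-w_P.
\]
Since $\dv(a)=(p-1)\bigl(\Delta+\dv(dx\wedge dy)\bigr)$ on $X$, we have
\begin{equation}
    \label{E:weights}
    w_P-\delta_P\in\Z,\qquad \sum_Pw_P=0,\qquad \sum_P\delta_P=-K_X\cdot C.
\end{equation}

The next lemma replaces the classical statement that the characteristic forms
have no poles at the singularities of $C$.

\begin{lemma}[Residue lemma]
    \label{L:residue}
    Let $P\in\tC\setminus B$. The completion of $\oE$ at $P$ contains an element
    $c$ with $c^{1-p}=a$, and $\Res_P(c\,\alpha_i)=0$ for $1\le i\le d$.
\end{lemma}
\begin{proof}
    Let $K^s\subset\oK$ be the separable closure of $K$, and let $R$ be the
    henselization of the local ring of $X_{K^s}$ at the image of $P$. This is a
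    regular local ring with separably closed residue field. The derivation
    $\partial_i$ extends uniquely to $K^s$. It then acts on $\OO_{X_{K^s}}$,
    killing $\OO_X$, and so it acts on $R$.

    The ring $\overline R=R\otimes_{K^s}\oK$ is the henselization of $X_{\oK}$
    at the image of $P$, and $\Spec\overline R\to\Spec R$ is a homeomorphism.
    So the branch of $C_{\oK}$ given by $P$ is the zero set of a prime factor
    $s_1\in R$ of a local equation of $C$. Since $C_{\oK}$ is reduced, $s_1$ is
    a reduced equation for this branch. In particular, it is irreducible in the
    completion $\oK[[u,v]]$ of $\overline R$. The point of this construction is
    that $\partial_is_1\in R$.

    Let $\omega_1$ be a local generator of $\omega_X$ at $\nu(P)$, and write
    $\sigma=a_1\omega_1^{1-p}$. As $P\notin B$, the function $a_1$ is a unit, so
    $a_1=b^{p-1}$ with $b\in R^\times$. Put $\omega=\omega_1/b$, and define $c$
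    by $\omega=c\,dx\wedge dy$. Then $\sigma=\omega^{1-p}$, which means that
    $c^{1-p}=a$.

    At the generic point of the branch, $s$ and $s_1$ differ by a unit.
    Therefore
    \[
        c\,\alpha_i=-(\partial_is_1)\,\frac{c\,dx}{\partial_ys_1}
    \]
    on the branch. Up to sign, this is the Poincar\'e residue of
    $(\partial_is_1)\,\omega/s_1$. We compute it in the coordinates $u,v$,
    labeled so that $\partial s_1/\partial v$ is nonzero on the branch. Then
    $s_1$ is a unit times a Weierstrass polynomial $W\in\oK[[u]][v]$ that is
    irreducible and separable over $\oK((u))$, and
    \[
        c\,\alpha_i=\frac{H\,du}{\partial W/\partial v}
        \qquad\text{for some } H\in\oK[[u]][v].
    \]
    By Euler's lemma \cite[Chapter III, \S6]{Ser79}, the trace of
    $H/(\partial W/\partial v)$ to $\oK((u))$ lies in $\oK[[u]]$. Residues are
    compatible with traces, so
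    \[
        \Res_P(c\,\alpha_i)
        =\Res_{u=0}\Tr\Bigl(\frac{H}{\partial W/\partial v}\Bigr)du=0.
        \qedhere
    \]
\end{proof}

\begin{proposition}
    \label{P:poles}
    For all sufficiently large $e$ and all $i$, we have
    $v_P(\Psi^e\alpha_i)\ge0$ for every $P\in B$, and $v_P(\Psi^e\alpha_i)\ge1$
    for every $P\notin B$.
\end{proposition}
\begin{proof}
    For any $\alpha$ we have $\ord_P(a\alpha)+1=v_P(\alpha)+pw_P$. Hence
    \eqref{E:local} gives
    \[
        v_P(\Psi\alpha)\ge v_P(\alpha)/p.
    \]
    The values of $v_P$ on nonzero forms lie in $(p-1)^{-1}\Z$, and
    $v_P(\alpha_i)<0$ for only finitely many $P$. So for large $e$ we have
    $v_P(\Psi^e\alpha_i)\ge0$ at every point.

    Now let $P\notin B$, and take $c$ as in \cref{L:residue}. Then
    $v_P(\alpha)=\ord_P(c\alpha)+1$ and
    \begin{equation}
        \label{E:untwist}
        c\,\Psi(\alpha)=\cC(c^pa\alpha)=\cC(c\alpha).
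    \end{equation}
    Thus $c\,\Psi^e(\alpha_i)=\cC^e(c\alpha_i)$ has at worst a simple pole at
    $P$. Its residue is zero by \cref{L:residue} and \eqref{E:local}. It is
    therefore regular at $P$, which is the claim.
\end{proof}

\begin{example}[A moving cusp]
    \label{Ex:cusp}
    The iteration cannot be omitted. Let $p=3$, and consider the plane cubics
    $y^2=x^3+t$. Split $\P^2$ by a triangle $\Delta$ that does not contain the
    line $y=0$. The generic curve has a cusp at $(-t^{1/3},0)$, which does not
    lie on $\Delta$, and its normalization is $x=z^2-t^{1/3}$, $y=z^3$. The
    characteristic form is
    \[
        \alpha_1=\frac{dx}{2y}=\frac{dz}{z^2}.
    \]
    It has a double pole at the point above the cusp, where $w_P=0$.
\end{example}

\section{Hasse--Witt matrices in a linear system}
\label{S:linear}

In this section, $X$ is a smooth connected projective variety of dimension
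$n\ge2$ with a splitting $\varphi$. We prove a version of \cref{P:independence}
for linear systems, in which the divisors may be reducible or nonreduced. We then
relate it to the defect.

\subsection{A lower bound for the stable rank}
Let $L$ be a line bundle, and let $b_1,\dots,b_N$ be a basis of $V=H^0(X,L)$.
The splitting induces a $p^{-1}$-linear map $\varphi:H^0(X,L^p)\to V$ with
$\varphi(h^p)=h$. For $s\in V$, define
\[
    \Psi_s:V\to V,\qquad \Psi_s(h)=\varphi(s^{p-1}h).
\]
The same definition applies over any algebraically closed extension of $k$.

Write $\varphi(u)=\sum_j\lambda_j(u)^{1/p}\,b_j$. The $\lambda_j$ are $k$-linear
forms on $H^0(X,L^p)$, and $\lambda_j(b_i^p)$ is $1$ if $i=j$ and $0$ otherwise.
For $s=\sum_is_ib_i$, let $A=A(s)$ be the matrix with entries
\[
    A_{ji}=\lambda_j(s^{p-1}b_i).
\]
These are homogeneous polynomials of degree $p-1$ in $s_1,\dots,s_N$. Let $A_0$
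be the identity matrix, and let $A_e=A_{e-1}^{(p)}A$, where the superscript
denotes the entrywise $p$-th power. By induction,
\begin{equation}
    \label{E:matrix}
    \Psi_s^e(b_i)=\sum_j\bigl((A_e)_{ji}\bigr)^{1/q}\,b_j.
\end{equation}

The arguments below adapt the proof that the divided differential of a lifting
of Frobenius is generically invertible; see \cite{MS87}.

\begin{lemma}
    \label{L:closed}
    The form $\theta_j=\sum_iA_{ji}\,ds_i$ is a sum of $s_j^{p-1}ds_j$ and the
    differential of a polynomial in $s_1,\dots,s_N$.
\end{lemma}
\begin{proof}
    We have $\theta_j=\lambda_j(s^{p-1}ds)$. Expanding $d(s^p)/p$ over $\Z$ and
    reducing modulo $p$ gives
    \[
        s^{p-1}ds=\sum_ib_i^p\,s_i^{p-1}ds_i
        +\sum_I\frac{(p-1)!}{I_1!\cdots I_N!}\,b^I\,d(s_1^{I_1}\cdots s_N^{I_N}),
    \]
    where $I$ runs over the tuples with sum $p$ and with all entries less than
    $p$. Now apply $\lambda_j$.
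\end{proof}

\begin{proposition}
    \label{P:rank}
    Let $S\subset V$ be an irreducible closed subvariety. At the geometric
    generic point $s$ of $S$, the stable rank of $\Psi_s$ is at least $\dim S$.
\end{proposition}
\begin{proof}
    Let $K=k(S)$ and $m=\dim S$. For $e\ge0$, consider the forms
    $\theta_{e,j}=\sum_i(A_e)_{ji}\,ds_i$ in $\Omega^1_{K/k}$. For $e\ge1$ we
    have
    \[
        \theta_{e,j}=\sum_l\bigl((A_{e-1})_{jl}\bigr)^p\,\theta_l.
    \]
    By \cref{L:closed}, this form is closed and
    $\cC(\theta_{e,j})=\theta_{e-1,j}$.

    We claim that $\theta_{e,1},\dots,\theta_{e,N}$ span $\Omega^1_{K/k}$. For
    $e=0$, this holds because the $s_j$ generate $K$. If it holds for $e-1$,
    then there are indices $j_1,\dots,j_m$ with
    \[
        \cC(\theta_{e,j_1}\wedge\dots\wedge\theta_{e,j_m})
        =\theta_{e-1,j_1}\wedge\dots\wedge\theta_{e-1,j_m}\ne0,
    \]
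    so it holds for $e$. Hence $A_e$ has rank at least $m$ over $K$ for every
    $e$, and \eqref{E:matrix} finishes the proof.
\end{proof}

\begin{corollary}
    \label{C:coefficient}
    The coefficient of $(s_1\cdots s_N)^{p-1}$ in $\det A$ is $1$.
\end{corollary}
\begin{proof}
    By \cref{L:closed}, the Cartier operator of $k(s_1,\dots,s_N)$ sends
    $\theta_1\wedge\dots\wedge\theta_N=\det A\;ds_1\wedge\dots\wedge ds_N$ to
    $ds_1\wedge\dots\wedge ds_N$. Now compare constant terms in \eqref{E:top}.
\end{proof}

\subsection{Comparison with the defect}
Suppose now that $\sigma=\tau^{p-1}$. For $s\in V$, let $\Phi_s$ be the
$p$-linear endomorphism of $H^n(X,L^{-1})$ induced by $u\mapsto s^{p-1}u^p$.

\begin{lemma}
    \label{L:defect}
    Let $s\ne0$, with divisor $D$. The nilpotent part of $\Phi_s$ has dimension
    $\df(D)$, and the stable rank of $\Psi_s$ is at most $N-\df(D)$.
\end{lemma}
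\begin{proof}
    Frobenius acts on the sequence
    \[
        0\to L^{-1}\xrightarrow{\ s\ }\OO_X\to\OO_D\to0,
    \]
    and its action on the first term is $u\mapsto s^{p-1}u^p$. Since $X$ is
    split, Frobenius is injective, and hence bijective, on every
    $H^i(X,\OO_X)$. The long exact sequence therefore identifies the nilpotent
    parts of $H^{n-1}(D,\OO_D)$ and $H^n(X,L^{-1})$.

    Under Serre duality, $\Phi_s$ is adjoint to the operator
    $\eta\mapsto\cC(s^{p-1}\eta)$ on $H^0(X,\omega_X\otimes L)$. So the
    nilpotent part of this operator also has dimension $\df(D)$. Taking
    $\omega_0=1/\tau$ and $a=1$ in \eqref{E:splitting}, we find
    \[
        \Psi_s(\tau\eta)=\tau\,\cC(s^{p-1}\eta).
    \]
    Thus multiplication by $\tau$ embeds that nilpotent part in the nilpotent
    part of $\Psi_s$.
\end{proof}

\section{Main results}
\label{S:main}

We now deduce the statements of the introduction. The results on surfaces follow
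from \cref{S:curves} and the Riemann--Roch theorem. The result on divisors
follows from \cref{S:linear} and purity.

\subsection{Proof of \texorpdfstring{\cref{T:severi}}{Theorem 1.1}}
We keep the notation of \cref{S:curves}.

\begin{proof}[Proof of \cref{T:severi}]
    (1) By \eqref{E:weights}, $w_P$ is an integer when $P\notin B$. Define a
    divisor on $\tC$ by
    \[
        G=-\sum_{P\notin B}w_P\,P-\sum_{P\in B}\bigl(\lceil w_P\rceil-1\bigr)P.
    \]
    By \cref{P:poles}, the forms $\Psi^e(\alpha_i)$ lie in
    $H^0(\tC,\Omega^1(G))$ for large $e$. They are independent by
    \cref{P:independence}, so
    \[
        d\le h^0(\tC,\Omega^1(G)).
    \]
    Again by \eqref{E:weights},
    \[
        \deg G=\sum_{P\in B}\bigl(w_P-\lceil w_P\rceil+1\bigr)
        =\sum_{P\in B}\bigl(\delta_P-\lceil\delta_P\rceil+1\bigr).
    \]
    Each summand is positive and at most $\delta_P$. If $B$ is nonempty, then
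    $0<\deg G\le-K_X\cdot C$, and Riemann--Roch gives
    \[
        d\le g-1+\deg G\le g-1-K_X\cdot C.
    \]
    If $B$ is empty, then $\deg G=0$, and $d\le g-1+h^0(\tC,\OO(-G))\le g$.

    (2) Write $1/\tau=c\,dx\wedge dy$ with $c\in k(X)^\times$. Then $c^{1-p}=a$,
    so \eqref{E:untwist} and the identity $v_P(\alpha)=\ord_P(c\alpha)+1$ hold
    on all of $\tC$. By \cref{P:poles}, there is an $e_0$ for which the forms
    $\cC^{e_0}(c\alpha_i)$ lie in $H^0(\tC,\Omega^1(B))$. By
    \cref{P:independence}, their images under every power of $\cC$ are
    independent. Hence $d$ is at most the stable rank of $\cC$ on this space,
    which is $f+\max\{r-1,0\}$ by \cref{L:log-rank}.
\end{proof}

\begin{proof}[Proof of \cref{C:expected}]
    Let $Z$ be such a component. The inequality $\dim Z\le-K_X\cdot C+g-1$ is
    \cref{T:severi} if $\dim Z\ge1$, and is clear if $\dim Z=0$.

    The opposite inequality is the usual estimate from deformation theory. Take
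    a closed point of $Z$ that lies on no other component, and let
    $\nu_0:\tC_0\to X$ be the normalization of the corresponding curve. By
    \cite[Theorem II.1.7]{Kol96}, applied over the deformation space of $\tC_0$,
    the space of stable maps has dimension at least
    \[
        \chi(\nu_0^*T_X)+3g-3=-K_X\cdot C+g-1
    \]
    at $\nu_0$. Nearby stable maps have smooth source and are birational onto
    their images. They are thus determined by their images, which lie in $Z$.

    Finally, suppose that $X$ is split by an anticanonical section. If
    $\dim Z=0$, then $g=0$. Otherwise \cref{T:severi}(2) gives
    $-K_X\cdot C+g-1\le f-K_X\cdot C-1$, so $f=g$.
\end{proof}

\begin{proof}[Proof of \cref{C:K3}]
    In both cases $\omega_X$ is trivial and Frobenius is bijective on
    $H^2(X,\OO_X)$. By duality, there is a generator $\omega$ of
    $H^0(X,\omega_X)$ with $\cC\omega=\omega$. So $X$ is split by
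    $\tau=1/\omega$, and $\Delta=0$. Part (1) is now \cref{T:severi}(2) with
    $r=0$.

    For (2), only finitely many translations preserve a given ample line bundle.
    The translation map $X\times Z\to\Hilb(X)$ therefore has finite fibers. A
    dense open part of its image is a family of integral curves of dimension
    $\dim Z+2$ and $p$-rank $f$. Apply \cref{T:severi}(2) to this family.
\end{proof}

\begin{remark}
    For an ordinary K3 surface, the weaker bound $\dim Z\le g$ can also be
    approached through \cite{PZ21}, since a family of dimension $d>g$ would make
    the $d$-th symmetric power of $X$ uniruled. The bound by the $p$-rank is
    more sensitive to ordinarity. On a product $E_1\times E_2$ of elliptic
    curves with $E_1$ supersingular, the curves $E_1\times\{x\}$ form a family
    with $\dim Z=g=1$ and $f=0$.
\end{remark}

\subsection{Proof of \texorpdfstring{\cref{T:divisors}}{Theorem 1.4}}
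We keep the notation of \cref{S:linear}.

\begin{proof}[Proof of \cref{T:divisors}]
    (1) Let $\widehat\Sigma_c\subset V$ be the set of $s$ for which the
    nilpotent part of $\Phi_s$ has dimension at least $c$. The matrix of
    $\Phi_s$ is polynomial in $s$, so this set is closed. By \cref{L:defect}, it
    is a cone whose projectivization is $\Sigma_c$. Let $S\ne\{0\}$ be an
    irreducible closed cone in $V$, and let $D$ be the divisor of its geometric
    generic point. By \cref{P:rank} and \cref{L:defect},
    \begin{equation}
        \label{E:codim}
        \df(D)\le N-\dim S=\codim S.
    \end{equation}
    In particular, the general member of $|L|$ has defect zero.

    We prove by induction on $c$ that every component $S\ne\{0\}$ of
    $\widehat\Sigma_c$ has codimension $c$. This is clear for $c=0$. For
    $c\ge1$, choose a component $S'$ of $\widehat\Sigma_{c-1}$ containing $S$.
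    It has codimension $c-1$, so its generic defect is exactly $c-1$ by
    \eqref{E:codim}. Thus $S$ is a component of the locus in $S'$ where the
    stable rank of $\Phi_s$ drops. By \cref{L:purity}, it has codimension one in
    $S'$.

    (2) By \eqref{E:codim} and (1), the generic defect on a component of
    $\Sigma_c$ is exactly $c$. So it suffices to show that $\Sigma_c$ is
    nonempty in the stated range, which we do by induction. Let $c\ge1$, and let
    $S'\ne\{0\}$ be a component of $\widehat\Sigma_{c-1}$. It contains the
    origin. There $\Phi_0=0$ has a nilpotent part of dimension
    $h^0(\omega_X\otimes L)\ge c$. So the stable rank drops somewhere on $S'$,
    and by \cref{L:purity} it drops on a set of dimension $N-c$. Since
    $c\le\dim|L|=N-1$, this set contains a nonzero point.

    (3) The polynomial $\det A$ is homogeneous of degree $N(p-1)$. The sum of a
    monomial over $\F_p^N$ vanishes unless each exponent is a positive multiple
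    of $p-1$. By \cref{C:coefficient},
    \[
        \sum_{s\in\F_p^N}\det A(s)=(-1)^N\ne0.
    \]
    Hence $\Psi_s$ is bijective for some $s\in\F_p^N$, and this $s$ is nonzero.
    Its divisor has defect zero by \cref{L:defect}.
\end{proof}

\end{document}
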